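\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}

\title{Pinning Theorem and Nilpotency Dichotomy for\\ Group-labeled Submodular Minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a submodular function on an ordered ground set whose elements are labeled by a group $G$, not necessarily abelian. A set is \emph{$F$-avoiding} if the ordered product of its labels lies outside a given finite set $F\subseteq G$. For every group $G$ of triangular matrices over a field, we prove that a min-cost $F$-avoiding set can be found in polynomial time for every fixed $|F|$ if and only if $G$ is nilpotent. The algorithm comes from a general pinning theorem: under a constraint $\Phi(X)\ne0$, where $\Phi$ is an exponential polynomial of bounded order, some optimum becomes an unconstrained minimizer once a bounded number of elements are fixed. This allows congruences with arbitrary constant moduli to be combined with nonlinear constraints. We also classify all finite groups up to approximation. Nilpotent groups admit an approximation scheme, and the others admit no constant-factor approximation.
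\end{abstract}

\section{Introduction}

Let $E$ be a linearly ordered set of $n$ elements. Let $\cL\subseteq 2^E$ be a \emph{lattice}, that is, a nonempty family closed under union and intersection, and let $f\colon\cL\to\R$ be a submodular cost function. Given a group $G$ and a labeling $\ell\colon E\to G$, write $\ell(X)$ for the product of the labels of $X$, taken in the order of $E$. For a finite $F\subseteq G$, call $X$ \emph{$F$-avoiding} if $\ell(X)\notin F$. For abelian $G$, Liu, Oki, and Xu~\cite{LOX} showed that a min-cost $F$-avoiding base of a matroid lies within $|F|$ exchanges of any min-cost base. We study the same constraint for submodular minimization, which includes minimum cuts in digraphs.

Here a constrained optimum may differ from the unconstrained one in almost every element, so closeness must be measured differently. A set $S\in\cL$ is \emph{pinned} by $(A,B)$ if it is the smallest minimizer of $f$ on $\{X\in\cL: A\subseteq X\subseteq E\setminus B\}$. If some optimum is pinned by sets of size at most $d$, then it can be found with $O(n^{2d})$ unconstrained minimizations. We ask which constraints have this property with $d$ independent of $n$.

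Gr\"otschel, Lov\'asz, and Schrijver~\cite{GLS} solved the case of a parity constraint. Goemans and Ramakrishnan~\cite{GR} showed that $d=1$ suffices for a larger class, the parity families. N\"agele, Sudakov, and Zenklusen~\cite{NSZ} proved that $d=m-1$ suffices for a congruence modulo a prime power $m$, and asked about other moduli. Brakensiek, Gopi, and Guruswami~\cite{BGG} showed that the set-system argument of~\cite{NSZ} gives no bounded $d$ when $m$ has two distinct prime factors. They asked whether the problem is hard for $m=6$, and, for constraint satisfaction, what happens over non-abelian groups. For global cuts in undirected graphs, N\"agele and Zenklusen~\cite{NZ} gave a randomized approximation scheme for every constant modulus. Recently, Mizutani~\cite{Miz} solved submodular minimization over complements of hierarchical families, such as unions of a constant number of lattices.

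Our main theorem concerns a class of constraints that contains both linear congruences and nonlinear conditions. An \emph{exponential polynomial} over a field $K$ is a function
\begin{equation}\label{eq:Phi}
 \Phi(X)=\sum_{j=1}^s Q_j(X)\,w_j(X),\qquad w_j(X)=\prod_{e\in X}w_j(e),
\end{equation}
where $w_j(e)\in K\setminus\{0\}$ and each $Q_j$ is a nonzero multilinear polynomial over $K$ in the characteristic vector of $X$. Its \emph{order} is $\sum_j(\deg Q_j+1)$, as for linear recurrences. A family $\cF\subseteq2^E$ is \emph{$\kappa$-algebraic} over $K$ if it is a union of any number of families $\{X:\Phi(X)\neq0\}$, each with $\Phi$ of order at most $\kappa$.

\begin{theorem}[Pinning]\label{thm:pin}
For every $\kappa\ge1$ there is an integer $d(\kappa)$ with the following property. Let $f$ be submodular on a lattice $\cL$, and let $\cF$ be $\kappa$-algebraic over some field. Then every inclusion-wise minimal minimizer of $f$ on $\cL\cap\cF$ is pinned by sets of size at most $d(\kappa)$.
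\end{theorem}

The theorem provides the algorithmic half of the following dichotomy. As usual, $f$ is given by a value oracle, $\cL$ is given by a digraph, and group operations take unit time.

\begin{theorem}[Dichotomy]\label{thm:dichotomy}
\leavevmode
\begin{enumerate}
\item[(i)] If $G$ is a nilpotent group of upper triangular $s\times s$ matrices over a field, then a min-cost $F$-avoiding set can be found in deterministic polynomial time for fixed $s$ and $|F|$.
\item[(ii)] Let $G$ be any group that is not nilpotent, and fix $\alpha\ge1$. Even for $F=\{1\}$ and $f\ge0$, every randomized algorithm that finds an $\alpha$-approximate solution with probability at least $1/2$ needs $n^{\Omega(\log n)}$ queries for infinitely many $n$.
\end{enumerate}
\end{theorem}

Part (i) applies to finitely generated torsion-free nilpotent groups, which are unitriangular~\cite{Jen}. It also applies to the direct product of a finite $p$-group with a finite abelian group, whose regular representation over $\overline{\mathbb F}_p$ is triangularizable. Theorem~\ref{thm:pin} further allows different kinds of constraints to be imposed together.

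\begin{corollary}\label{cor:list}
Submodular minimization is solvable in polynomial time under a constant number of constraints, all taken from one of the following two lists. Degrees, moduli, and the sizes of forbidden sets are constants.
\begin{enumerate}
\item[(a)] $\ell(X)\notin F$ for a labeling in an arbitrary abelian group; $P(X)\notin F$ for a real polynomial $P$; and $X\notin\cL'$ for a lattice $\cL'$.
\item[(b)] Linear congruences with arbitrary moduli, and polynomial congruences modulo powers of one prime $p$.
\end{enumerate}
\end{corollary}

The commutative linear case of either list answers the question of~\cite{NSZ}. The total weight of the arcs leaving $X$ is a quadratic polynomial, so the corollary also permits constraints on the arcs of a cut alongside those on its vertices.

A weaker, purely combinatorial condition suffices for approximation. Let $B_1,\dots,B_m$ be disjoint nonempty sets, all disjoint from $Y$. The sets $Y\cup\bigcup_{i\in I}B_i$ for $I\subseteq[m]$ are the \emph{vertices} of a \emph{cube} of dimension $m$ with \emph{directions} $B_i$. The \emph{isolation number} $\iota(\cF)$ is the largest dimension of a cube whose only vertex in $\cF$ is its smallest or its largest one.

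\begin{theorem}[Approximation]\label{thm:ptas}
Let $f\ge0$, let $k\ge1$, and let $\cF$ be given by a membership oracle with $\iota(\cF)\le k$. For $\varepsilon\in(0,1)$, a $(1+\varepsilon)$-approximate minimizer of $f$ on $\cL\cap\cF$ can be found in $n^{O(k\log(2k/\varepsilon))}$ time. In particular, $F$-avoiding minimization over a fixed finite group $G$ has a polynomial-time approximation scheme for all $F$ if and only if $G$ is nilpotent.
\end{theorem}

Parity families have isolation number at most one, so one might hope to make this scheme exact. That is impossible, and some further hypothesis is needed in Theorem~\ref{thm:pin}.

\begin{theorem}\label{thm:barrier}
There are explicit families with isolation number at most $3$ over which exact submodular minimization needs $2^{\Omega(\sqrt n)}$ queries, even with randomization.
\end{theorem}

Our bound on $d(\kappa)$ is very large, and for prime-power congruences the bound of~\cite{NSZ} is much better. Among finite groups, we leave the exact complexity open for nilpotent groups with two or more non-abelian Sylow subgroups.

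\subsection{Techniques}

\paragraph{Pinning theorem.}
As in~\cite{GR,NSZ}, pinning reduces to a hitting problem. We are given a submodular $g$, we know that $\Phi(\emptyset)\neq0$ and that $\Phi$ vanishes wherever $g$ is negative, and we want a small set meeting all negative sets. Earlier proofs use only that certain minimizers form a union-closed family. By~\cite{BGG} this is not enough, so we use the values of $g$.

We induct on the order of $\Phi$. Deleting a few elements produces a region $U$ in which $g$ is only slightly negative. If the negative sets in $U$ are hard to hit, M\"obius inversion yields many disjoint blocks of $U$ on which some of the $w_j$ differ from the others. If a very negative set $Y$ cuts these blocks cheaply, then adding pieces of them to $Y$ keeps it negative. This forces a proper subsum of~\eqref{eq:Phi} to vanish at $Y$. We charge $Y$ for the cost of cutting the blocks, which gives a new submodular function and a constraint of smaller order. Finally, the charge can always be paid: if $Y$ cuts many blocks expensively, then filling some of them gains enough to pay for the rest.

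\paragraph{Approximation and lower bounds.}
Both positive results use the fact that a lattice generated by cheap sets contains a cheap feasible set whenever it contains a feasible one. For Theorem~\ref{thm:dichotomy}(ii), we combine the commutator construction of Barrington, Straubing, and Th\'erien~\cite{BST} with a hidden-set argument in the style of Svitkina and Fleischer~\cite{SF}. The correspondence between nilpotent groups and low-degree polynomials also appears in~\cite{BST}.

\subsection{Organization}
Section~\ref{sec:prelim} collects basic facts, and Section~\ref{sec:pin} proves Theorem~\ref{thm:pin}. Section~\ref{sec:alg} gives the algorithms, and Section~\ref{sec:lower} gives the lower bounds.

\section{Preliminaries}\label{sec:prelim}

The smallest minimizer of a submodular function on a lattice can be computed in strongly polynomial time~\cite{Sch}.

For any $Z\subseteq E$, the families $\{X:Z\cup X\in\cF\}$ and $\{X:Z\setminus X\in\cF\}$ have isolation number at most $\iota(\cF)$. The isolation number of a union of families is at most the largest of their isolation numbers.

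Let $Y$ be a member of a lattice $\cM$, and let $Y\cup B_1,\dots,Y\cup B_m$ be the minimal members properly containing $Y$, with each $B_i$ disjoint from $Y$. The $B_i$ are pairwise disjoint, and they define the \emph{cover cube} of $Y$. Every member not contained in $Y$ contains some $B_i$. Hence, if $A$ has one element from each $B_i$, then $Y$ is the largest member of $\cM$ avoiding $A$.

The \emph{derivative} of a function $\psi$ on a cube is $\sum_{I\subseteq[m]}(-1)^{|I|}\psi(Y\cup\bigcup_{i\in I}B_i)$. It is zero if $\psi$ agrees on the cube with a polynomial of degree less than $m$.

For $\Phi$ as in~\eqref{eq:Phi} and $J\subseteq[s]$, put $\Phi_J=\sum_{j\in J}Q_jw_j$. Each direction $B$ of a cube \emph{induces} a partition of $[s]$, in which $j$ and $j'$ share a class if $w_j(B)=w_{j'}(B)$. If $\Phi$ has order at most $\kappa$, there are at most $\kappa^\kappa$ such partitions.

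\begin{lemma}\label{lem:exp}
Let $\Phi$ have order at most $\kappa$.
\begin{enumerate}
\item[(a)] The family $\{X:\Phi(X)\neq0\}$ has isolation number at most $\kappa$.
\item[(b)] Let $J\subseteq[s]$ and suppose that $\Phi$ vanishes on a cube. Suppose also that for all $j\in J$ and $j'\notin J$, at least $\kappa^{\kappa+1}$ directions $B$ satisfy $w_j(B)\neq w_{j'}(B)$. Then $\Phi_J$ vanishes on the cube.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify a cube with $\{0,1\}^m$. Each term of $\Phi$ takes the form $q(y)\prod_i\theta_i^{y_i}$, without an increase in degree. The operator $\psi\mapsto\psi|_{y_i=1}-\theta\,\psi|_{y_i=0}$, where $\theta\neq0$, replaces $q$ by $\theta_i\,q|_{y_i=1}-\theta\,q|_{y_i=0}$. It never raises the degree, and it lowers the degree if $\theta=\theta_i$. So a term is annihilated by $\deg q+1$ suitable operators, which may use any distinct coordinates. If $\theta\neq\theta_i$, the operator multiplies the coefficient of each maximum-degree monomial not involving $y_i$ by $\theta_i-\theta\neq0$.

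(a) On a cube of dimension at least $\kappa$, at most $\kappa$ operators annihilate $\Phi$. However, each operator preserves the property of being nonzero at exactly one vertex.

(b) First consider a cube of dimension $\kappa$ whose directions all induce the same partition. On this cube, the terms of one class add up to a single term. If one such class sum is nonzero, fix a maximum-degree monomial of it. There are enough coordinates outside this monomial to annihilate all the other class sums, and the monomial survives. So if the total vanishes, every class sum vanishes.

Now take the given cube and a pair $j\in J$, $j'\notin J$. Some $\kappa$ directions induce a common partition that separates $j$ from $j'$. Apply the preceding paragraph to every face spanned by these directions. It shows that if $\Phi_P$ vanishes on the whole cube, then so does $\Phi_{P\cap P'}$ for every class $P'$ of this partition. Starting with $P=[s]$ and going through all pairs, we partition $J$ into sets $P$ for which $\Phi_P$ vanishes.
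\end{proof}

Let $g$ be submodular on a lattice $\cL\ni\emptyset$, with $g(\emptyset)=0$. A set $X\in\cL$ is \emph{negative} if $g(X)<0$. For $V\subseteq E$, define
\[
 \mu(V)=-\min\{g(X):X\in\cL,\ X\subseteq V\},\qquad
 \tau(V)=\min\{|A|:\mu(V\setminus A)=0\}.
\]
Thus $\tau(V)$ is the least size of a set meeting all negative subsets of $V$. Let $V^\circ$ be the smallest set attaining the first minimum. If $V\subseteq V'$, then submodularity gives $g(V^\circ\cap V'^\circ)\le g(V^\circ)$, so $V^\circ\subseteq V'^\circ$. It follows that $(V\setminus A)^\circ=(V^\circ\setminus A)^\circ$.

A set $U$ with $U^\circ=U$ is a \emph{core}. Nonempty cores are negative. For a core $U$ and $A\subseteq U$, put
\[
 U[A]=\bigcap_{a\in A}(U-a)^\circ,\qquad U[\emptyset]=U.
\]
Write $e\preceq e'$ if $e'\notin(U-e)^\circ$. This relation on $U$ is reflexive. It is transitive because $e\preceq e'$ implies $(U-e)^\circ\subseteq(U-e')^\circ$. We call its equivalence classes \emph{blocks} and its down-closed sets \emph{ideals}. The largest ideal avoiding $A$ is $U[A]$, so the ideals form a sublattice of $\cL$. The directions of the cover cube of an ideal $Y$ are the minimal blocks of $U\setminus Y$. Every core $Z\subseteq U$ is an ideal, since $e\notin Z$ implies $Z\subseteq(U-e)^\circ$.

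For $X\in\cL$ with $X\subseteq U$, let $c_U(X)=g(X)+\mu(U)$. This function is nonnegative and submodular, so its value on a union or an intersection is at most the sum of its values on the sets involved. In particular,
\begin{equation}\label{eq:ideal}
 c_U(U[A])\le\sum_{a\in A}\bigl(\mu(U)-\mu(U-a)\bigr)\le|A|\,\mu(U).
\end{equation}
Moreover, $c_U(X)$ bounds the cost of adding $X$ to any $Y\in\cL$:
\begin{equation}\label{eq:add}
 g(Y\cup X)\le g(Y)+g(X)-g(Y\cap X)\le g(Y)+c_U(X).
\end{equation}

\section{Pinning Theorem}\label{sec:pin}

The main work of this section is the following hitting theorem.

\begin{theorem}\label{thm:hit}
For every $\kappa\ge1$ there is an integer $d(\kappa)$ with the following property. Let $g$ be submodular on a lattice $\cL\ni\emptyset$. Let $\Phi$ be an exponential polynomial of order at most $\kappa$ such that $\Phi(\emptyset)\neq0$, and $\Phi(X)=0$ whenever $g(X)<0$. Then some set of at most $d(\kappa)$ elements meets every $X\in\cL$ with $g(X)<0$.
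\end{theorem}

The hypotheses imply $g(\emptyset)\ge0$. Lowering $g(\emptyset)$ preserves submodularity, so we may assume that $g(\emptyset)=0$.

\subsection{Families of small isolation number}

In this subsection, $\cF$ is any family with $\iota(\cF)\le k$, where $k\ge1$.

\begin{lemma}\label{lem:decay}
Suppose that $\emptyset\in\cF$.
\begin{enumerate}
\item[(a)] For every core $U$, there is $A\subseteq U$ with $|A|\le k$ and $U[A]\in\cF$.
\item[(b)] Suppose that no negative set is in $\cF$. For every $V\subseteq E$ and integer $t\ge0$, there is $A$ with $|A|\le kt$ and $\mu(V\setminus A)\le e^{-t}\mu(V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A maximal ideal in $\cF$ is the only vertex of its cover cube in $\cF$. So this cube has at most $k$ directions.

(b) Suppose that $\mu(V)>0$, and apply (a) to $U=V^\circ$. Since $U[A]$ is not negative, $c_U(U[A])\ge\mu(U)$. By~\eqref{eq:ideal}, some $a\in A$ has $\mu(V-a)\le(1-1/k)\mu(V)$. Repeat this $kt$ times, stopping if $\mu$ becomes zero.
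\end{proof}

\begin{lemma}\label{lem:cheap}
Let $c\ge0$ be submodular on a lattice $\cM$. Suppose that $\cM$ is generated, under union and intersection, by sets of cost at most $\lambda$. For every $X\in\cM\cap\cF$ with $c(X)>18k^2\lambda$, there is $X'\in\cM\cap\cF$ with $c(X')\le\frac78c(X)$. Hence, if $\cM\cap\cF\neq\emptyset$, it has a member of cost at most $18k^2\lambda$.
\end{lemma}
\begin{proof}
Define $g^+(Y)=c(X\cup Y)-c(X)$ for $Y\subseteq E\setminus X$, and $g^-(Y)=c(X\setminus Y)-c(X)$ for $Y\subseteq X$, whenever the right-hand sides are defined. Both functions are submodular and at least $-c(X)$. Call $Y$ feasible if the corresponding set $X\cup Y$ or $X\setminus Y$ is in $\cF$.

Run the following procedure for each function $g\in\{g^+,g^-\}$, with $V$ its ground set. Start with $A=\emptyset$. While $\mu(V\setminus A)>c(X)/4$, put $U=(V\setminus A)^\circ$ and choose a feasible $U[A']$ with $|A'|\le k$, using Lemma~\ref{lem:decay}(a). If $g(U[A'])\le-\mu(U)/2$, we have found $X'$. Otherwise, \eqref{eq:ideal} gives $a\in A'$ with $\mu(U-a)\le(1-\frac1{2k})\mu(U)$, and we add $a$ to $A$. Since $e^{-3/2}<1/4$, at most $3k$ elements are added.

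Suppose that neither run finds $X'$, and let $A^+\subseteq E\setminus X$ and $A^-\subseteq X$ be the final sets. Every $Z\in\cM$ that contains $A^-$ and avoids $A^+$ satisfies
\[
 c(Z)\ge c(X\cup Z)+c(X\cap Z)-c(X)\ge c(X)/2.
\]
For $a\in A^-$ and $b\in A^+$, some generator $Z_{ab}$ contains $a$ but not $b$, because $X$ does. Then $Z=\bigcup_a\bigcap_bZ_{ab}$ contains $A^-$, avoids $A^+$, and has cost at most $9k^2\lambda$. If $A^+$ or $A^-$ is empty, a union or an intersection of at most $3k$ generators serves the same purpose. This contradicts $c(X)>18k^2\lambda$.
\end{proof}

\subsection{Reducing the order}\label{sec:reduce}

Let $\kappa\ge2$, and suppose that Theorem~\ref{thm:hit} holds for order $\kappa-1$ with the bound $d'$. Set
\[
 C=18\kappa^2,\qquad T=\kappa^{\kappa+3},\qquad m=T+d'+CT,\qquad D=\kappa^\kappa(m+\kappa).
\]
Throughout this subsection, $g$ and $\Phi$ are as in Theorem~\ref{thm:hit}, and $U$ is a core with $\tau(U)\ge D$. Write $c=c_U$ and $\lambda_0=(m+\kappa)\mu(U)$.

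\begin{lemma}\label{lem:cube}
The function $\psi=\Phi/w_1$ has nonzero derivative on the cover cube of some ideal, and this cube has dimension at least $D$.
\end{lemma}
\begin{proof}
By M\"obius inversion, there is a function $\alpha$ on the ideals with $\psi(Y)=\sum_{Y'\supseteq Y}\alpha(Y')$. Every ideal $Y'\supsetneq Y$ contains a direction of the cover cube of $Y$. Hence the derivative of $\psi$ on this cube is $\alpha(Y)$.

For a core $Z\subseteq U$, let $\beta(Z)$ be the sum of $\alpha(Y)$ over the ideals $Y$ with $Y^\circ=Z$. Since $Z\subseteq Y$ is equivalent to $Z\subseteq Y^\circ$, we have $\psi(Z)=\sum_{Z'\supseteq Z}\beta(Z')$. As $\psi$ vanishes on nonempty cores, so does $\beta$, by downward induction. Thus $\beta(\emptyset)=\psi(\emptyset)\neq0$, and some ideal $Y$ has $\alpha(Y)\neq0$ and $Y^\circ=\emptyset$.

Let $A$ consist of one element from each minimal block of $U\setminus Y$. The core $(U\setminus A)^\circ$ is an ideal avoiding $A$. It is therefore contained in $Y$, and so it is empty. Hence $|A|\ge\tau(U)\ge D$.
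\end{proof}

\begin{lemma}\label{lem:blocks}
There are a nonempty set $J\subsetneq[s]$, ideals $W,W_1,\dots,W_m$, and blocks $B_1,\dots,B_m$ such that:
\begin{enumerate}
\item[(a)] $\Phi_J(W)\neq0$;
\item[(b)] $W_i\cap W_{i'}=W$ for $i\neq i'$, each $B_i$ lies in $W_i\setminus W$, and each $W\cup B_i$ is an ideal;
\item[(c)] $w_j(B_i)\neq w_{j'}(B_i)$ for all $i\in[m]$, $j\in J$, and $j'\notin J$;
\item[(d)] $c(W)\le\lambda_0$, and $c(W_i)\le\lambda_0$ for all $i\in[m]$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the cube of Lemma~\ref{lem:cube}, some $m+\kappa$ directions induce the same partition of $[s]$. The derivative on the cube is a signed sum of the derivatives on the faces spanned by these directions. So $\Phi/w_1$ has nonzero derivative on one such face.

For each class $J$ and each $j\in J$, the function $\Phi_J/w_j$ is a polynomial of degree less than $\kappa$ on this face. The class containing $1$ therefore contributes zero to the derivative. So $\Phi_J$ is not identically zero on the face for some other class $J$. By taking a minimal monomial, we find a vertex $W'$ with $\Phi_J(W')\neq0$ that uses fewer than $\kappa$ directions of the face. Let $B_1,\dots,B_m$ be unused directions. Then (c) holds.

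Let $W\supseteq W'$ be maximal among the ideals that avoid $B_1,\dots,B_m$ and satisfy (a). The $B_i$ are minimal blocks of $U\setminus W$. The other minimal blocks span a cube on which $\Phi_J$ is nonzero only at $W$. By Lemma~\ref{lem:exp}(a), there are at most $\kappa$ of them. Let $R$ contain one element of each minimal block of $U\setminus W$, so that $W=U[R]$ and $|R|\le m+\kappa$. Put $W_i=U[R\setminus B_i]$. Then (b) holds, and (d) follows from~\eqref{eq:ideal}.
\end{proof}

We next select a few elements in each $B_i$. For $\lambda\ge\lambda_0$, let $\cM_\lambda$ be the lattice generated by
\[
 \{X\in\cL: X\subseteq U,\ c(X)\le\lambda\}.
\]
The generators include $U$ and all the sets $(U-e)^\circ$, so $\cM_\lambda$ contains every ideal. A \emph{$\lambda$-atom} is a maximal subset of $U$ whose elements are not separated by any member of $\cM_\lambda$. Each $B_i$ is a union of $\lambda$-atoms, and the partition into atoms becomes finer as $\lambda$ grows.

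Fix $i\in[m]$, $j\in J$, and $j'\notin J$. The function $\theta=w_j/w_{j'}$ is multiplicative over disjoint unions, and $\theta(B_i)\neq1$. Whenever a set with $\theta\neq1$ is partitioned, one of the parts has $\theta\neq1$. Following such parts through the finitely many partitions, we obtain an element $a_{ijj'}\in B_i$ such that
\begin{equation}\label{eq:track}
 \text{for every $\lambda\ge\lambda_0$, the $\lambda$-atom $H$ containing $a_{ijj'}$ satisfies $w_j(H)\neq w_{j'}(H)$.}
\end{equation}
Let $A_i$ be the set of these elements over all pairs $(j,j')$. Then $|A_i|\le\kappa^2$.

\begin{lemma}\label{lem:subsum}
Let $I\subseteq[m]$ with $|I|=T$. Let $Y\in\cL$ contain $W$ and avoid $A_i$ for all $i\in I$. If
\[
 g(Y)+C\lambda_0+C\sum_{i\in I}c(Y\cap W_i)<0,
\]
then $\Phi_J(Y)=0$.
\end{lemma}
\begin{proof}
Put $\lambda=\lambda_0+\sum_{i\in I}c(Y\cap W_i)$, so that $g(Y)<-C\lambda$. We first claim that
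\begin{equation}\label{eq:vanish}
 \Phi(Y\cup X)=0\qquad\text{for all }X\in\cM_\lambda.
\end{equation}
The family $\{X:\Phi(Y\cup X)\neq0\}$ has isolation number at most $\kappa$. If it meets $\cM_\lambda$, then by Lemma~\ref{lem:cheap} it has a member $X\in\cM_\lambda$ with $c(X)\le C\lambda$. By~\eqref{eq:add}, the set $Y\cup X$ is negative. This contradicts $\Phi(Y\cup X)\neq0$.

Assign $\kappa^{\kappa+1}$ indices of $I$ to each pair $(j,j')$ with $j\in J$ and $j'\notin J$, using no index twice. Suppose that $i$ is assigned to $(j,j')$. Let $\theta=w_j/w_{j'}$, and let $H\subseteq B_i$ be the $\lambda$-atom containing $a_{ijj'}$. The set $Y\cap W_i$ is a generator of $\cM_\lambda$ that avoids $a_{ijj'}$. Hence $Y\cap H=\emptyset$.

Let $X''$ be the smallest member of $\cM_\lambda$ containing $W\cup H$, and let $X'=X''\setminus H$. For $e\in X'\setminus W$, every member containing $H$ contains $e$. Since $e\notin H$, the smallest member containing $e$ must avoid $H$. The set $X'$ is the union of these smallest members and $W$, so $X'\in\cM_\lambda$. Both $X'$ and $X''$ lie between $W$ and $W\cup B_i$, and by~\eqref{eq:track},
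\[
 \theta(X''\setminus Y)=\theta(X'\setminus Y)\,\theta(H)\neq\theta(X'\setminus Y).
\]
So we can choose $X_i\in\{X',X''\}$ with $\theta(X_i\setminus Y)\neq1$.

The sets $X_i\setminus Y\subseteq B_i$ are nonempty and pairwise disjoint. By~\eqref{eq:vanish}, $\Phi$ vanishes on the cube that has these directions and smallest vertex $Y$. Lemma~\ref{lem:exp}(b) gives $\Phi_J(Y)=0$.
\end{proof}

We now apply the induction hypothesis and show that the extra cost in Lemma~\ref{lem:subsum} can be paid. Set
\[
 t=m\kappa^2+\binom mTd',\qquad C'=(1+C+CT)(m+\kappa).
\]

\begin{lemma}\label{lem:step}
There is $A\subseteq E$ with $|A|\le t$ and $\mu(E\setminus A)\le C'\mu(U)$.
\end{lemma}
\begin{proof}
Let $I\subseteq[m]$ with $|I|=T$. Consider the lattice of sets $X\subseteq E\setminus W$ such that $W\cup X\in\cL$ and $X$ avoids $\bigcup_{i\in I}A_i$. It contains $\emptyset$. On this lattice, the function
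\[
 g_I(X)=g(W\cup X)+C\lambda_0+C\sum_{i\in I}c\bigl((W\cup X)\cap W_i\bigr)
\]
is submodular. The exponential polynomial $X\mapsto\Phi_J(W\cup X)$ has order at most $\kappa-1$. It is nonzero at $\emptyset$, and by Lemma~\ref{lem:subsum} it vanishes wherever $g_I<0$. By induction, there is a set $A'_I\subseteq E\setminus W$ of size at most $d'$ that meets every $X$ with $g_I(X)<0$. Let $A$ be the union of all the sets $A_i$ and $A'_I$.

Let $Z\in\cL$ avoid $A$, and put $Z_0=Z\cup W$. By~\eqref{eq:add}, $g(Z_0)\le g(Z)+\lambda_0$. Put $h_i=c(Z_0\cap W_i)$. Let $I$ consist of $T$ indices with the smallest values $h_i$, and let $h=\max_{i\in I}h_i$. The sets $W_i\setminus W$ are pairwise disjoint and $m-T-d'=CT$. So there is $I'\subseteq[m]\setminus I$ with $|I'|=CT$ such that $W_i$ avoids $A'_I$ for all $i\in I'$. Let
\[
 Y=Z_0\cup\bigcup_{i\in I'}W_i.
\]
Add the sets $W_i$ for $i\in I'$ one at a time. Just before $W_i$ is added, the current set meets $W_i$ in exactly $Z_0\cap W_i$. By submodularity, this step increases $g$ by at most
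\[
 g(W_i)-g(Z_0\cap W_i)=c(W_i)-h_i\le\lambda_0-h.
\]
Hence $g(Y)\le g(Z)+\lambda_0+CT(\lambda_0-h)$.

The set $Y$ avoids $A'_I$. For each $i\in I$, it avoids $A_i$ and satisfies $Y\cap W_i=Z_0\cap W_i$. Therefore
\[
 0\le g_I(Y\setminus W)\le g(Y)+C\lambda_0+CTh\le g(Z)+(1+C+CT)\lambda_0.
\]
This says that $g(Z)\ge-C'\mu(U)$.
\end{proof}

\subsection{Proof of the pinning theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
If $\kappa=1$, then $\Phi$ never vanishes, so we can take $d(1)=0$. Let $\kappa\ge2$, and use the constants of Section~\ref{sec:reduce} with $d'=d(\kappa-1)$. Choose an integer $L$ with $e^L>C'$, and put $d(\kappa)=t+\kappa L+D$.

Among all sets of size at most $t$, let $A$ minimize $\mu_0=\mu(E\setminus A)$. We are done if $\mu_0=0$. Otherwise, Lemmas~\ref{lem:exp}(a) and~\ref{lem:decay}(b) give a set $A'$ of size at most $\kappa L$ such that the core $U=(E\setminus(A\cup A'))^\circ$ has $\mu(U)\le e^{-L}\mu_0$. If $\tau(U)\ge D$, then Lemma~\ref{lem:step} gives a set of size at most $t$ whose deletion reduces $\mu$ to at most $C'e^{-L}\mu_0<\mu_0$. This contradicts the choice of $A$. Thus $\tau(U)<D$, and $\tau(E)\le|A|+|A'|+\tau(U)\le d(\kappa)$.
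\end{proof}

The remaining step follows~\cite{GR,NSZ}.

\begin{proof}[Proof of Theorem~\ref{thm:pin}]
Let $S$ be an inclusion-wise minimal minimizer of $f$ on $\cL\cap\cF$. Choose $\Phi$ of order at most $\kappa$ such that $\Phi(S)\neq0$ and $\Phi$ vanishes outside $\cF$.

Apply Theorem~\ref{thm:hit} to $Y\mapsto f(S\cup Y)-f(S)$ and $Y\mapsto\Phi(S\cup Y)$ on the ground set $E\setminus S$. This gives $B\subseteq E\setminus S$ with $|B|\le d(\kappa)$ such that $f(X)\ge f(S)$ for all $X\in\cL$ with $S\subseteq X\subseteq E\setminus B$.

For small $\delta>0$, the submodular function $Y\mapsto f(S\setminus Y)-f(S)-\delta|Y|$ on the ground set $S$ is negative exactly when $Y\neq\emptyset$ and $f(S\setminus Y)\le f(S)$. In that case $\Phi(S\setminus Y)=0$, by the choice of $S$. The function $Y\mapsto\Phi(S\setminus Y)$ has order at most $\kappa$, because the weights $w_j(e)$ are invertible. So Theorem~\ref{thm:hit} gives $A\subseteq S$ with $|A|\le d(\kappa)$ such that $f(X)>f(S)$ for all $X\in\cL$ with $A\subseteq X\subsetneq S$.

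For every $X\in\cL$ with $A\subseteq X\subseteq E\setminus B$, we now have
\[
 f(X)\ge f(S\cup X)+f(S\cap X)-f(S)\ge f(S\cap X)\ge f(S).
\]
The last inequality is strict unless $S\subseteq X$. Hence $(A,B)$ pins $S$.
\end{proof}

\section{Algorithms for finding \texorpdfstring{$F$}{F}-avoiding sets}\label{sec:alg}

\subsection{Exact algorithm}

The algorithm is the enumeration of~\cite{NSZ}. For all disjoint $A,B$ of size at most $d(\kappa)$, compute the set pinned by $(A,B)$, if there is one. Return the cheapest of these sets that lies in $\cF$, or report infeasibility if none does. By Theorem~\ref{thm:pin}, this is correct whenever $\cF$ is $\kappa$-algebraic. The algorithm needs only a membership test for $\cF$ and never computes $\Phi$.

It remains to show that our constraints are algebraic. The order of a product is at most the product of the orders, since $a+b+1\le(a+1)(b+1)$ for $a,b\ge0$. So the intersection of a $\kappa$-algebraic and a $\kappa'$-algebraic family over the same field is $\kappa\kappa'$-algebraic.

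\begin{proof}[Proof of Corollary~\ref{cor:list}]
For (a), work over $\mathbb C$ and treat one forbidden value $\gamma$ at a time. Complex characters separate the elements of any abelian group. So $\ell(X)\neq\gamma$ if and only if $\chi(\ell(X))-\chi(\gamma)\neq0$ for some character $\chi$, and this function has order at most $2$. The function $P(X)-\gamma$ has order at most $\deg P+1$. A lattice is defined by conditions of the forms $e\in X$, $e\notin X$, and $e\in X\Rightarrow e'\in X$. Hence its complement is $3$-algebraic.

For (b), work over $\overline{\mathbb F}_p$. By the Chinese remainder theorem, each modulus may be assumed to be prime to $p$ or a power of $p$. The indicator of a linear congruence modulo $q$, with $p\nmid q$, is a linear combination of $q$ characters. So it has order at most $q$. Now let $q$ be a power of $p$, and let $P=\sum_\sigma a_\sigma x^\sigma$ be an integer multilinear polynomial of degree $r$. In the ring $\mathbb F_p[z]/(z^q-1)$ we have
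\[
 z^{P(x)}=\prod_\sigma\bigl(1+x^\sigma(z^{a_\sigma}-1)\bigr)\qquad\text{for }x\in\{0,1\}^E.
\]
Since $(z-1)^q=0$, the right-hand side has degree at most $r(q-1)$ in $x$. Its coefficient of $z^b$ is the indicator of $P(x)\equiv b\pmod q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(i)]
We first recall the standard decomposition of a nilpotent triangular group. The group $G$ preserves a complete flag in $K^s$ and acts on the successive quotients by characters. Suppose that two consecutive characters differ at $\gamma\in G$. On the corresponding two-dimensional subquotient, choose a basis that is compatible with the flag and makes $\gamma$ diagonal. If some $\gamma'\in G$ is not diagonal in this basis, then all the iterated commutators $[\gamma',\gamma,\dots,\gamma]$ act as nontrivial unitriangular matrices. This contradicts nilpotency. So the subquotient splits, and the two characters can be swapped.

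We can therefore move all occurrences of any character $\chi$ to the front of the flag. This gives an invariant subspace $V_\chi$ whose composition factors are exactly these occurrences. Distinct $V_\chi$ share no composition factor, so $K^s=\bigoplus_\chi V_\chi$.

In a suitable basis of $V_\chi$, each label acts as $\chi(\ell(e))(\mathrm{Id}+N_e)$ with $N_e$ strictly upper triangular. If $x$ is the characteristic vector of $X$, then $\ell(X)$ acts on $V_\chi$ as
\[
 \prod_{e\in X}\chi(\ell(e))\cdot\prod_{e\in E}(\mathrm{Id}+x_eN_e).
\]
The entries of the second product have degree less than $\dim V_\chi$. So in the combined basis, every entry of $\ell(X)$ has order at most $s$. Two matrices differ if and only if some entry differs. Hence the $F$-avoiding sets form an $(s+1)^{|F|}$-algebraic family.
\end{proof}

\subsection{Approximation scheme}

\begin{lemma}\label{lem:const}
Let $c\ge0$ be submodular on $\cL$, and let $\iota(\cF)\le k$ with $k\ge1$. An $18k^2$-approximate minimizer of $c$ on $\cL\cap\cF$ can be found in $n^{O(k)}$ time, if this family is nonempty.
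\end{lemma}
\begin{proof}
Add two dummy elements, one in every member of $\cL$ and one in none, and let $\cF$ ignore them. For each pair $(a,b)$, compute a cheapest $Z_{ab}\in\cL$ that contains $a$ but not $b$. Let $\lambda_{ab}$ be its cost, or $\infty$ if there is no such set. Let $S$ be an optimum, and guess
\[
 \lambda=\max\{\lambda_{ab}:a\in S,\ b\notin S\}\le c(S)
\]
among the $O(n^2)$ possibilities.

Let $\cM$ be the lattice of sets $X\in\cL$ with $\lambda_{ab}\le\lambda$ for all $a\in X$ and $b\notin X$. It contains $S$ and every member of $\cL$ of cost at most $\lambda$. Each $X\in\cM$ equals $\bigcup_{a\in X}\bigcap_{b\notin X}Z_{ab}$. So $\cM$ is generated by sets of cost at most $\lambda$, and all its members cost at most $(n+2)^2\lambda$.

A maximal member of $\cM\cap\cF$ has a cover cube of dimension at most $k$. It is thus the largest member of $\cM$ avoiding some set of at most $k$ elements, and enumeration finds a member of $\cM\cap\cF$. The procedure in Lemma~\ref{lem:cheap} takes $n^{O(k)}$ time, since $A'$ can also be found by enumeration. After $O(\log n)$ applications, the cost is at most $18k^2\lambda$.
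\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ptas}]
Let $S$ be an optimum, and let $t=\lceil\ln(36k^2/\varepsilon)\rceil$. Apply Lemma~\ref{lem:decay}(b) to $Y\mapsto f(S\setminus Y)-f(S)$ and to $Y\mapsto f(S\cup Y)-f(S)$, both of which are at least $-f(S)$. This gives $A\subseteq S$ and $B\subseteq E\setminus S$, each of size at most $kt$, such that every $X\in\cL$ with $A\subseteq X\subseteq E\setminus B$ satisfies
\[
 f(X)\ge f(S\cup X)+f(S\cap X)-f(S)\ge(1-2e^{-t})f(S).
\]
Guess $A$ and $B$. Let $f_0$ be the minimum of $f$ on this sublattice, and apply Lemma~\ref{lem:const} to $f-f_0$ on it. The output costs at most $f_0+18k^2(f(S)-f_0)\le(1+\varepsilon)f(S)$.

For the statement on groups, we show that an intersection of two families $\cF_1,\cF_2$ with isolation numbers at most $k$ has isolation number bounded in terms of $k$. We use Folkman's theorem~\cite{GRS}: for $m$ large in terms of $k$, every $2$-coloring of the nonempty subsets of $[m]$ admits $k+1$ disjoint nonempty sets whose nonempty unions all have the same color.

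Consider an $m$-dimensional cube whose smallest or largest vertex is in $\cF_1\cap\cF_2$. Index the vertices by the directions in which they differ from this vertex, and color them by membership in $\cF_1$. Folkman's theorem gives a $(k+1)$-dimensional cube at this vertex whose other vertices all have one color. Since $\iota(\cF_1)\le k$, they are all in $\cF_1$. Since $\iota(\cF_2)\le k$, one of them is also in $\cF_2$.

A finite nilpotent group is the direct product of its Sylow subgroups. Prescribing the component of $\ell(X)$ in one Sylow subgroup gives an algebraic family, by the proof of Theorem~\ref{thm:dichotomy}(i). By Lemma~\ref{lem:exp}(a), this family has bounded isolation number. The $F$-avoiding sets are a union of intersections of boundedly many such families, so the scheme applies. The converse is Theorem~\ref{thm:dichotomy}(ii).
\end{proof}

\section{Lower bounds}\label{sec:lower}

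\subsection{Groups that are not nilpotent}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}(ii)]
Let $k$ be large, $b=2^k$, and $h=\lfloor k/(2\alpha)\rfloor$. Since $G$ is not nilpotent, some left-normed commutator $[\gamma_1,\dots,\gamma_k]$ is not the identity. As a word in the letters $\gamma_i^{\pm1}$, it has length less than $2^{k+1}$. Replace each letter by $b$ consecutive elements carrying that label. This defines $E$ and $\ell$, with $n<2^{2k+1}$.

For $i\in[k]$ and $u\in[b]$, form a \emph{class} of \emph{type} $i$ from the $u$-th element of every occurrence of $\gamma_i^{\pm1}$. If $X$ is a union of classes, $m_i$ of them of type $i$, then
\[
 \ell(X)=[\gamma_1^{m_1},\dots,\gamma_k^{m_k}].
\]
This is the identity if some $m_i=0$, and it is not the identity if all $m_i=1$.

Let $\bar X$ be the set of classes meeting $X$. Let $\pi(X)$ be the number of these classes not contained in $X$; this function is submodular. Choose a set $H$ consisting of one uniformly random class of each type, and define
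\begin{align*}
 f_0(X)&=k\pi(X)+\min\{k,|\bar X|\},\\
 f_H(X)&=k\pi(X)+\min\bigl\{k,\ |\bar X\setminus H|+\min\{h,|\bar X\cap H|\}\bigr\}.
\end{align*}
In each line, the second summand is a matroid rank function evaluated at $\bar X$. So both functions are submodular.

Every $\{1\}$-avoiding set has $f_0\ge k$, whereas the union of the classes in $H$ is $\{1\}$-avoiding and has $f_H=h$. Hence an $\alpha$-approximate solution for $f_H$ is a set on which $f_H$ and $f_0$ differ. This requires $|\bar X\cap H|>h$ and $|\bar X\setminus H|<k$, so $|\bar X|<2k$. For a fixed $X$, it therefore has probability at most $2^{2k}b^{-h}=2^{-\Omega(k^2)}$.

Fix the random bits of an algorithm making at most $q$ queries, and run it on $f_0$. It can succeed on $f_H$ only if the two functions differ on one of its queries or on its output. Averaging over the random bits gives $(q+1)2^{-\Omega(k^2)}\ge1/2$. Thus $q=n^{\Omega(\log n)}$.
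\end{proof}

\subsection{Isolation number three}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Take $D$ \emph{levels}, each with two \emph{nodes}. Join every two nodes on different levels by an \emph{edge}, whose level is the larger of the levels of its ends. Let $E$ consist of all nodes and edges, so that $n=2D^2$. Let $\cL$ consist of the sets that contain both ends of each of their edges.

Level $j$ is \emph{complete} in $X\in\cL$ if $X$ has exactly one node of level $j$ and contains every edge of level $j$ whose ends are in $X$. There are $2^D$ \emph{full} sets, in which all levels are complete. Let $\cI$ consist of the non-full sets $X\in\cL$ that have no node on their first incomplete level. Put $\cF=2^E\setminus\cI$.

We show that $\iota(\cF)\le3$. The family $\cI$ is closed under intersection. Indeed, for two of its members, consider the first level on which they do not contain the same single node. Their intersection is complete before this level and has no node on it. This settles cubes whose only vertex in $\cF$ is the smallest one.

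Next suppose that $X\in\cF$ and $X\setminus B_i\in\cI$ for four disjoint sets $B_i\subseteq X$. Then $X\in\cL$, as it is the union of two members. Let $j$ be the first incomplete level of $X$, with $j=D+1$ if $X$ is full. Let $j_i$ be the first incomplete level of $X\setminus B_i$. If $j_i=j$, then $B_i$ contains the nodes of $X$ on level $j$, and there is at least one. If $j_i>j$, then $X$ must have two nodes on level $j$, and $B_i$ contains one of them. So $j_i\ge j$ for at most two indices, and we may assume that $j_1,j_2<j$. For $i=1,2$, the set $B_i$ contains the unique node of $X$ on level $j_i$. These two nodes are distinct, and the edge joining them is in $X$. This edge must lie in both $B_1$ and $B_2$, a contradiction.

Let $m_j$ and $z_j$ be the numbers of nodes and edges of $X$ on level $j$, and put
\[
 h_j(X)=m_j-1+\sum_{l<j}(m_l+m_j-1)-z_j,\qquad h(X)=\sum_{j=1}^D(20D)^{D-j}h_j(X).
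\]
The function $h$ is modular, and $|h_j|\le8D$. If the levels before $j$ are complete, then $h_j=(m_j-1)+((j-1)m_j-z_j)$. This equals $0$ if level $j$ is complete, equals $-1$ if $m_j=0$, and is at least $1$ otherwise. So the first incomplete level determines the sign of $h$. In particular, $h=0$ on the full sets, and $h\ge1$ on the other members of $\cL\cap\cF$.

For a full set $S$, define
\[
 f_S(X)=n^2h(X)+|X|(n-|X|)-\mathbf 1\{X=S\}.
\]
The middle term satisfies the submodular inequality with slack at least $2$ on incomparable sets, so $f_S$ is submodular. All full sets have the same size, so $S$ is the unique minimizer of $f_S$ on $\cL\cap\cF$. A query at any other set reveals only that this set is not $S$. Finding a uniformly random $S$ with probability at least $1/2$ therefore takes $\Omega(2^D)$ queries.
\end{proof}

\end{document}
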